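\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Minimality and stability of saddle-shaped solutions]
{Minimality and stability of saddle-shaped solutions for general bistable nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the saddle-shaped solution of $-\Delta u=f(u)$ in $\R^{2m}$ is a global minimizer whenever $2m\geq 8$ and $f$ is an odd bistable nonlinearity which is concave in $(0,1)$. The range of dimensions is optimal. For this class only stability was known, and only for $2m\geq 14$. Minimality was recently obtained by Lee and Sarnataro for $f(u)=u-u^3$.

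We then remove the concavity assumption. For every odd bistable $f$, the saddle-shaped solution is unique, it is stable if $2m\geq 8$, and it is a global minimizer if $2m\geq 10$. More generally, every even double-well potential admits a stable saddle-shaped solution in all dimensions $2m\geq 8$, as conjectured by Liu, Wang, and Wei.
\end{abstract}

\maketitle

\section{Introduction}

We study the solutions of
\begin{equation}\label{eq}
-\Delta u=f(u)\quad\text{in }\R^{2m}
\end{equation}
which vanish on the Simons cone. The function $f\in C^{1,\alpha}([-1,1])$ will always be odd, with $f(1)=0$, and we set $G(\rho)=\int_\rho^1 f$. We use three hypotheses, each stronger than the previous one:
\begin{align}
&G>0\ \text{ in }(-1,1); \label{well}\\
&f>0\ \text{ in }(0,1)\quad\text{and}\quad f'(0)>0>f'(1); \label{bist}\\
&\text{\eqref{bist} holds and $f$ is concave in }[0,1]. \label{conc}
\end{align}
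Under \eqref{well} we call $G$ a \emph{double-well potential}, and under \eqref{bist} we call $f$ \emph{bistable}. The Allen-Cahn nonlinearity $u-u^3$ satisfies \eqref{conc}. The function $(u+ku^3)(1-u^2)$ with $k>1$ is bistable but does not satisfy \eqref{conc}.

For $x=(x^1,x^2)\in\R^m\times\R^m$ we write
$$
s=|x^1|,\qquad t=|x^2|,\qquad y=\frac{s+t}{\sqrt2},\qquad z=\frac{s-t}{\sqrt2}.
$$
The Simons cone is $\cC=\{s=t\}$. It is the boundary of $\cO=\{s>t\}$, and $|z|$ is the distance to $\cC$. For functions of $s$ and $t$, the words even and odd refer to the exchange of these two variables. A \emph{saddle-shaped solution} is an odd solution $u=u(s,t)$ of \eqref{eq} with $0<u<1$ in $\cO$. We call it \emph{monotone} if
\begin{equation}\label{mono}
u_s\geq 0\geq u_t\quad\text{in }\R^{2m}\qquad\text{and}\qquad u_y\geq0\quad\text{in }\cO.
\end{equation}

Equation \eqref{eq} comes from the energy
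$$
\cE(v,\Omega)=\int_\Omega\Big\{\frac12|\nabla v|^2+G(v)\Big\}\,dx .
$$
A solution $u$ is a \emph{global minimizer} if $\cE(u,\Omega)\leq\cE(v,\Omega)$ whenever $\Omega$ is a bounded open set and $v$ is a Lipschitz function with $|v|\leq1$ and $v=u$ outside $\Omega$. By truncation, the constraint $|v|\le 1$ is irrelevant for any nonnegative extension of $G$. A solution $u$ is \emph{stable} if
\begin{equation}\label{stable}
\int_{\R^{2m}}\big\{|\nabla\xi|^2-f'(u)\xi^2\big\}\,dx\geq0\quad\text{for all }\xi\in C^\infty_c(\R^{2m}).
\end{equation}

The cone $\cC$ minimizes area exactly when $2m\geq8$ \cite{BDG}. This led Jerison and Monneau \cite{JM} and Cabr\'e \cite{C} to ask whether saddle-shaped solutions are global minimizers in these dimensions. For $f(u)=u-u^3$, global minimizers are one-dimensional up to dimension $7$ by a theorem of Savin \cite{Sa}. In dimension $8$, Liu, Wang, and Wei \cite{LWW1} constructed global minimizers whose zero set is asymptotic to $\cC$, using as barriers the solutions of Pacard and Wei \cite{PW}. The following is known about saddle-shaped solutions.

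\begin{theorem}[\textbf{\cite{CT1,CT2,C,LWW2,LS}}]\label{known}
{\rm (a)} Let $f\in C^{2,\alpha}$ satisfy $f''<0$ in $(0,1)$. Then there is exactly one saddle-shaped solution in each even dimension. It is unstable if $2m\leq6$ and stable if $2m\geq14$.

{\rm (b)} Let $f(u)=u-u^3$ and $2m\geq8$. Then the saddle-shaped solution is stable, and in fact a global minimizer.
\end{theorem}

In part (a), existence and instability are due to Cabr\'e and Terra \cite{CT1,CT2}, after work of Dang, Fife, and Peletier \cite{DFP} and of Schatzman \cite{Sc} in the plane. Uniqueness and stability are due to Cabr\'e \cite{C}. In part (b), stability in dimensions $8$, $10$, and $12$ was obtained by Liu, Wang, and Wei \cite{LWW2}, through estimates based on the explicit one-dimensional solution. They conjectured that stability holds in dimension $8$ for general double-well potentials. The minimality in (b) is a recent theorem of Lee and Sarnataro \cite{LS}.

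We first show that uniqueness does not depend on concavity.

\begin{theorem}\label{unique}
Assume \eqref{bist} and let $2m\geq2$. Then \eqref{eq} has exactly one saddle-shaped solution, and it is monotone.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{bist} and let $u$ be the saddle-shaped solution.

{\rm (a)} If $2m\geq8$ and $f$ is concave in $[0,1]$, then $u$ is a global minimizer. Moreover, if $\Omega$ is a bounded open set and $w\in C^2(\Omega)\cap C(\overline\Omega)$ solves $-\Delta w=f(w)$ in $\Omega$, with $|w|\leq1$ and $w=u$ on $\partial\Omega$, then $w\equiv u$.

{\rm (b)} If $2m\geq10$, then $u$ is a global minimizer, with no further assumption on $f$.
\end{theorem}

Thus, for every nonlinearity considered in \cite{C}, the saddle-shaped solution is a global minimizer if and only if $2m\geq8$. For stability, even the sign of $f$ is irrelevant.

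\begin{theorem}\label{stab}
If $2m\geq8$, every monotone saddle-shaped solution of \eqref{eq} is stable.
\end{theorem}

The next proposition provides such a solution for every even double-well potential. Together with Theorem~\ref{stab}, it confirms the conjecture of \cite{LWW2}.

\begin{proposition}\label{exist}
Assume \eqref{well} and let $2m\geq2$. There is a monotone saddle-shaped solution $u$ such that $u\to1$ uniformly as $z\to+\infty$, and $u\geq v$ in $\cO$ for every saddle-shaped solution $v$. If \eqref{bist} holds, then also
\begin{equation}\label{slope}
y\,u_y\leq z\,u_z\quad\text{in }\cO.
\end{equation}
\end{proposition}

Let us describe the proofs. In \cite{C,LWW2}, stability follows from a positive supersolution of the linearized equation, and checking it requires information on $D^2u$. This is where concavity is used there. We construct instead a vector field $W$ with $\dv W-|W|^2\geq f'(u)$. It is not a gradient, and this freedom allows us to cancel all the second derivatives of $u$.

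The proof of Theorem~\ref{main}(a) follows the strategy of Lee and Sarnataro \cite{LS}. We take from them the splitting of an extremal solution into odd and even parts, the sign conditions on these parts, and the use of the stress-energy tensor. We carry out the argument in a ball, where the boundary term turns out to have a sign. This avoids the asymptotic analysis of \cite{LS} and the minimizers of \cite{LWW1}, and it applies to solutions that are not minimizers.

That argument compares the values of $f'$ at symmetric points, so Theorem~\ref{main}(b) needs a different idea. We describe a competitor by the displacement of its level sets along the hyperbolas $\{st=\text{const}\}$. The change in potential energy is then linear in the displacement, and a Pohozaev identity for $u$ eliminates $f$ altogether. What remains is an elementary inequality in three real variables. Our choice of Pohozaev field does not satisfy this inequality when $m=4$, so one case is left.

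\medskip
\noindent\textbf{Open Question 1.6.} Is the saddle-shaped solution a global minimizer in $\R^8$ when $f$ is bistable but not concave in $[0,1]$?
\medskip

Section~2 contains the proofs of Proposition~\ref{exist} and Theorem~\ref{unique}. Stability is established in section~3. Parts (a) and (b) of Theorem~\ref{main} are proved in sections~4 and~5, respectively.

\section{Monotonicity and uniqueness of saddle-shaped solutions}

From now on $n:=m-1$. Bounded solutions of \eqref{eq} have bounded $C^{3,\alpha}$ norm. On functions of $s$ and $t$ we have $\Delta=\partial_{ss}+\partial_{tt}+n(\partial_s/s+\partial_t/t)$, and hence
\begin{equation}\label{comm}
\Delta w_s=(\Delta w)_s+\frac{n}{s^2}w_s,\qquad \Delta w_t=(\Delta w)_t+\frac{n}{t^2}w_t .
\end{equation}
If $u$ is a monotone saddle-shaped solution, the strong maximum principle applied to $\partial_{x_1}u$ in $\{x_1>0\}$ gives $u_s>0$ for $s>0$. By symmetry, $u_t<0$ for $t>0$.

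Fix $\Lambda>\max|f'|$, so that
$$
F(\rho):=f(\rho)+\Lambda\rho
$$
is odd and increasing. Let $K_\Lambda$ be the fundamental solution of $-\Delta+\Lambda$ which decays at infinity, and let $\cR h=K_\Lambda*h$.

\begin{lemma}\label{mp}
Let $\Omega\subset\R^{2m}\setminus\{0\}$ be open, and let $\chi\in C^2(\Omega)\cap C(\overline\Omega\setminus\{0\})$ be bounded. If $\Delta\chi\geq c(x)\chi$ in $\Omega$ with $c\geq\Lambda$, and $\chi\leq0$ on $\partial\Omega\setminus\{0\}$, then $\chi\leq0$.
\end{lemma}

\begin{proof}
For $C$ large, $\phi=C+\sqrt{1+|x|^2}+K_\Lambda$ satisfies $\Delta\phi\leq\Lambda\phi$ away from the origin. It tends to $+\infty$ at the origin and at infinity. Hence $\chi-\delta\phi$ cannot have a positive supremum, for any $\delta>0$.
\end{proof}

In particular, if $h=h(s,t)$ is bounded, odd, and nonnegative in $\cO$, then so is $\cR h$. For nonsmooth $h$ this follows by approximation. As in \cite{CT2}, we construct $u$ by monotone iteration. For the Allen-Cahn nonlinearity, \eqref{slope} was found in \cite{LWW2}, with a proof that uses concavity.

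\begin{proof}[Proof of Proposition~\ref{exist}]
Let $u^0=\operatorname{sign}(s-t)$ and $u^{k+1}=\cR F(u^k)$. In $\cO$ the functions $u^k$ are nonnegative, decrease with $k$, and lie above every saddle-shaped solution. They converge in $C^1_{\rm loc}$ to an odd solution $u$ of \eqref{eq}.

Let $w_R$ minimize $\cE(\cdot,B_R)$ among functions with $0\leq w\leq1$ that vanish on $\partial B_R$. It solves the equation, and $\cE(w_R,B_R)\leq CR^{2m-1}$. By \eqref{well}, $\max w_R\to1$ as $R\to\infty$. By induction, a translate of $w_R$ defined in a ball contained in $\cO$ lies below every $u^k$. Thus $u\to1$ uniformly as $z\to+\infty$. The strong maximum principle now gives $0<u<1$ in $\cO$.

Next, let $h=h(s,t)\in C^{1,\alpha}_{\rm loc}$ be bounded and odd, assume that it satisfies \eqref{mono}, and let $w=\cR h$. Lemma~\ref{mp}, applied to $-\partial_{x_1}w$ in $\{x_1>0\}$, gives $w_s\geq0$. By oddness, $w_t\leq0$. In $\{s>t>0\}$ we deduce from \eqref{comm} that
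$$
\Delta w_y=\Big(\Lambda+\frac n{s^2}\Big)w_y-h_y+\frac n{\sqrt2}\Big(\frac1{t^2}-\frac1{s^2}\Big)w_t\leq\Big(\Lambda+\frac n{s^2}\Big)w_y .
$$
Since $w_y=0$ on $\cC$ and $w_y=w_s/\sqrt2\geq0$ on $\{t=0\}$, the function $w$ satisfies \eqref{mono}.

Assume in addition that $th_s+sh_t\leq0$ and $\Delta w\leq0$ in $\cO$. With $r=|x|$, the function $\chi=(tw_s+sw_t)/r^2$ is bounded and vanishes on $\cC$ and on $\{t=0\}$. In $\{s>t>0\}$ it satisfies
$$
\Delta\chi=\Big(\Lambda+\frac n{s^2}+\frac n{t^2}\Big)\chi-\frac{th_s+sh_t}{r^2}-\frac{4st}{r^4}\Delta w .
$$
To see this, use the variables $\xi=s^2-t^2$ and $\eta=2st$, in which $\chi=2w_\eta$ and $\Delta=4r^2(\partial_{\xi\xi}+\partial_{\eta\eta}+n\partial_\eta/\eta)$. Lemma~\ref{mp} gives $tw_s+sw_t=yw_y-zw_z\leq0$ in $\cO$.

We apply these facts first to $h_j=\Lambda\tanh(j(s^2-t^2))$. This function is superharmonic in $\cO$, so $\Lambda\cR h_j\leq h_j$ and $\Delta\cR h_j\leq0$ there. Since $\cR h_j\to u^1$ in $C^1_{\rm loc}$, the function $u^1$ satisfies \eqref{mono} and \eqref{slope}. By induction, every $u^k$ satisfies \eqref{mono}. Under \eqref{bist} we have $\Delta u^{k+1}=\Lambda(u^{k+1}-u^k)-f(u^k)\leq0$ in $\cO$, so \eqref{slope} is preserved as well.
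\end{proof}

For uniqueness we slide dilations of $u$. As in \cite{C}, a narrow region next to the cone is treated separately.

\begin{proof}[Proof of Theorem~\ref{unique}]
Let $u$ be given by Proposition~\ref{exist} and let $v$ be any saddle-shaped solution. We must show that $u\leq v$ in $\cO$.

Let $\phi$ be the first Dirichlet eigenfunction of a ball $B_R$, with $R$ so large that the eigenvalue is less than $f'(0)$. Then $\delta\phi$ is a strict subsolution for all $\delta$ in some interval $(0,\delta_0]$. Place the ball inside $\cO$ and increase $\delta$ from $0$. No touching with $v$ can occur, so $v$ is bounded below by a positive constant in $\{z>R\}$. Every limit of translates of $v$ along which $z\to+\infty$ is therefore an entire solution with infimum $\iota\in(0,1]$. Since $f(\iota)\leq0$, we get $\iota=1$. Thus $v\to1$ uniformly as $z\to+\infty$.

Choose $c_0>0$ and $D>0$ such that $f'\leq-c_0$ in $[\inf_{\{z\geq D\}}v,1]$. For $d\in(0,D)$ let $\Sigma=\{d\leq z\leq D\}$. The Harnack inequality, applied to $v$ and to $1-v$, shows that $v(\Sigma)$ lies in a compact subset of $(0,1)$. For $\mu\geq1$ let $u_\mu(x)=u(x/\mu)$. It is a subsolution in $\cO$, since $f(u_\mu)\geq0$ there.

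We claim that if $d$ is small enough, independently of $\mu$, then
\begin{equation}\label{slab}
u_\mu\leq v\ \text{ in }\Sigma\quad\Longrightarrow\quad u_\mu\leq v\ \text{ in }\cO .
\end{equation}
Indeed, extend $w=(u_\mu-v)_+$ by zero outside $\cO$. In the sense of distributions, $(-\Delta+c_0)w\leq Cw\,\mathbf 1_{\{0<z<d\}}$ in $\R^{2m}$. Hence
$$
\sup w\leq C\,\big\|K_{c_0}*\mathbf 1_{\{0<z<d\}}\big\|_{L^\infty}\sup w .
$$
The norm on the right tends to $0$ with $d$, because the measure of $\{0<z<d\}\cap B_1(x)$ does so uniformly in $x$. This proves \eqref{slab}.

Since $u_\mu\leq Cz/\mu$, we get $u_\mu\leq v$ in $\cO$ for $\mu$ large. Let $\mu_*\geq1$ be the infimum of such $\mu$. The function $u$ is Lipschitz and nondecreasing in $y$, so it converges as $y\to\infty$, uniformly for $0\leq z\leq D$. Therefore $\mu\mapsto u_\mu$ is continuous into $L^\infty(\Sigma)$.

Suppose that $\mu_*>1$. By \eqref{slab}, the nonnegative function $v-u_{\mu_*}$ must tend to zero along a sequence $x_k\in\Sigma$. The uniform $C^3$ bounds then give $\liminf_k\Delta(v-u_{\mu_*})(x_k)\geq0$. But
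$$
\Delta(v-u_{\mu_*})(x_k)=-(1-\mu_*^{-2})f(v(x_k))+o(1),
$$
and $f(v)$ is bounded below by a positive constant in $\Sigma$. Hence $\mu_*=1$.
\end{proof}

\section{Stability in dimensions 8 and higher}

In this section, gradients and Hessians are taken in the $(y,z)$ plane, while $\dv$ and $\Delta$ are the operators of $\R^{2m}$. Thus, for a field $V=V^y\nabla y+V^z\nabla z$,
$$
\dv V=\partial_yV^y+\partial_zV^z+b\cdot V,\qquad b:=\frac{2n}{y^2-z^2}\,(y,-z).
$$

Let $u$ be a monotone saddle-shaped solution. In $\{st>0\}$ we have $u_z>0$, $|u_y|\leq u_z$, and $zu_y\geq0$. Assume $n\geq3$ and set
\begin{gather*}
\gamma=1+\frac3n\in(1,2],\qquad H=\gamma\,\frac zy,\qquad \psi=u_z+Hu_y>0,\\
\tau=(u_z,-u_y),\qquad h=\nabla H\cdot\nabla u,\qquad E=\nabla u_z+H\nabla u_y .
\end{gather*}

\begin{lemma}\label{field}
The $C^1$ vector field $W=-E/\psi+h\tau/\psi^2$ satisfies
$$
\dv W-|W|^2\geq f'(u)\quad\text{in }\{st>0\}.
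$$
\end{lemma}

\begin{proof}
Let $L=\Delta+f'(u)$. Differentiating \eqref{eq} gives
\begin{align*}
Lu_z&=\frac{2n}{(y^2-z^2)^2}\big\{(y^2+z^2)u_z-2yz\,u_y\big\},\\
Lu_y&=\frac{2n}{(y^2-z^2)^2}\big\{(y^2+z^2)u_y-2yz\,u_z\big\}.
\end{align*}
Since $\nabla\psi=E+u_y\nabla H$ and $\dv\tau=b\cdot\tau$, we have
\begin{align*}
\dv\Big(-\frac E\psi\Big)&=f'(u)-\frac{Lu_z+HLu_y+\nabla H\cdot\nabla u_y}{\psi}+\frac{|E|^2+u_yE\cdot\nabla H}{\psi^2},\\
\dv\Big(\frac{h\tau}{\psi^2}\Big)&=\frac{D^2H(\nabla u,\tau)+D^2u(\nabla H,\tau)+h\,b\cdot\tau}{\psi^2}-\frac{2h\,\tau\cdot(E+u_y\nabla H)}{\psi^3},\\
|W|^2&=\frac{|E|^2}{\psi^2}-\frac{2h\,\tau\cdot E}{\psi^3}+\frac{h^2|\nabla u|^2}{\psi^4}.
\end{align*}
In $I:=\dv W-|W|^2-f'(u)$, the terms with $|E|^2$ and $\tau\cdot E$ cancel. The remaining second derivatives of $u$ add up to
$$
\psi^{-2}\,D^2u\big(\nabla H,\,-\psi\,(1,0)+u_y(H,1)+\tau\big)=0 .
$$
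Therefore
\begin{multline*}
\psi^2I=-\psi\,(Lu_z+HLu_y)+h\,b\cdot\tau+D^2H(\nabla u,\tau)\\
-\frac{2h\,u_y\,\tau\cdot\nabla H}{\psi}-\frac{h^2|\nabla u|^2}{\psi^2}.
\end{multline*}

This is an algebraic expression in $(y,z,u_y,u_z)$. By homogeneity and symmetry we may assume that $y=u_z=1$, $z=\zeta\in[0,1)$, and $u_y=\ep\in[0,1]$. Let $e=\zeta\ep$ and $r=(1-e)/\psi\in[0,1]$. Then
\begin{gather*}
\psi=1+\gamma e,\qquad h=\gamma(1-e),\qquad \tau\cdot\nabla H=-\gamma(\zeta+\ep),\\
b\cdot\tau=\frac{2n(1+e)}{1-\zeta^2},\qquad D^2H(\nabla u,\tau)=\gamma(2e+\ep^2-1).
\end{gather*}
The first two terms of $\psi^2I$ add up to
$$
2n(\gamma-1)\Big\{\frac{1-e}{1-\zeta^2}+\frac{2\zeta\psi(\zeta-e)}{(1-\zeta^2)^2}-\frac{e\psi}{(1+\zeta)^2}\Big\}.
$$
Since $\zeta\geq e$ and $n(\gamma-1)=3$, this is at least
$$
6\Big\{\frac1{1+e}-\frac{e\psi}{(1+e)^2}\Big\}=\frac{6(1-\gamma e^2)}{(1+e)^2}.
$$
The other three terms add up to
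$$
\gamma(2e+\ep^2-1)+2\gamma^2r(e+\ep^2)-\gamma^2r^2(1+\ep^2)\geq\gamma(2e-1)-\gamma^2r^2 .
$$
Finally, $\gamma\leq2$ and $r\leq(1-e)/(1+e)$. We conclude that
\begin{align*}
(1+e)^2\psi^2I&\geq6-\gamma(1+3e^2-2e^3)-4(1-e)^2\\
&\geq e\,(8-10e+4e^2)\geq0 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
If $\xi$ has compact support in $\{st>0\}$, then
$$
0\leq\int|\nabla\xi+\xi W|^2=\int\big\{|\nabla\xi|^2-(\dv W-|W|^2)\xi^2\big\},
$$
and \eqref{stable} follows from Lemma~\ref{field}. The set $\{st=0\}$ is the union of two subspaces of codimension $m\geq4$, so it has zero capacity. Hence \eqref{stable} holds for all test functions.
\end{proof}

\section{Minimality for concave nonlinearities}

Assume \eqref{conc} and let $u$ be the saddle-shaped solution. In a ball $B_R$ centered at the origin, define $v^0\equiv1$ and
$$
(-\Delta+\Lambda)v^{k+1}=F(v^k)\ \text{ in }B_R,\qquad v^{k+1}=u\ \text{ on }\partial B_R .
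$$
These functions depend only on $s$ and $t$, decrease with $k$, and lie above $u$. They converge in $C^1(\overline B_R)$ to a solution $v\geq u$ of the equation. The functions $\tilde v^k(s,t)=-v^k(t,s)$ satisfy the same recursion, starting from $-1$, and increase to a solution $\tilde v\leq u$. Let
$$
S=\frac{v+\tilde v}2\qquad\text{and}\qquad T=\frac{v-\tilde v}2\geq0
$$
be the odd and even parts of $v$. The following inequalities are the analogue in a ball of those in \cite{LS}.

\begin{lemma}\label{signs}
In $\cO\cap B_R$ we have
\begin{equation}\label{ST}
0\leq S\leq u,\qquad S_y\geq0,\quad S_z\geq0,\qquad T_y\leq0,\quad T_z\leq0 .
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{ST} for the odd and even parts $S^k$ and $T^k$ of $v^k$, by induction. It holds for $S^0=0$ and $T^0=1$. Assume it for some $k$, and write
$$
2h^\pm=F(S^k+T^k)\pm F(S^k-T^k),\qquad F'_\pm=F'(S^k\pm T^k).
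$$
Then $(-\Delta+\Lambda)S^{k+1}=h^+$ and $(-\Delta+\Lambda)T^{k+1}=h^-$.

The function $F'$ is positive, even, and nonincreasing in $[0,1]$. In $\cO\cap B_R$ we therefore have $0<F'_+\leq F'_-$ and $0\leq h^+\leq F(S^k)\leq F(u)$. Since $S^{k+1}=u$ on $\partial(\cO\cap B_R)$, it follows that $0\leq S^{k+1}\leq u$ in $\cO\cap B_R$. In addition,
\begin{align*}
2\nabla h^+&=(F'_++F'_-)\nabla S^k-(F'_--F'_+)\nabla T^k,\\
2\nabla h^-&=(F'_++F'_-)\nabla T^k-(F'_--F'_+)\nabla S^k .
\end{align*}
Thus, if $(w,h)$ is either $(S^{k+1},h^+)$ or $(-T^{k+1},-h^-)$, we have $(-\Delta+\Lambda)w=h$ with $h_y\geq0$ and $h_z\geq0$ in $\cO\cap B_R$.

Suppose that the minimum $\mu$ of $\min\{w_y,w_z\}$ over $\overline{\cO\cap B_R}$ is negative. It is not attained at the origin, where $\nabla w=0$. Nor is it attained on $\partial B_R$. Indeed, there $\nabla(S^{k+1}-u)$ and $-\nabla T^{k+1}$ are nonnegative multiples of the outer normal $(y,z)/R$, while $u_y\geq0$ and $u_z\geq0$.

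By \eqref{comm}, with $A=\frac n2(t^{-2}+s^{-2})$ and $B=\frac n2(t^{-2}-s^{-2})$,
$$
\Delta w_y=(\Lambda+A)w_y-Bw_z-h_y,\qquad \Delta w_z=(\Lambda+A)w_z-Bw_y-h_z .
$$
Since $0\leq B\leq A$, the minimum is not attained in $\{s>t>0\}\cap B_R$. Consider next a point of $\cC$. If $w=S^{k+1}$, then $w_y=0$ and $w_z\geq0$ there. If $w=-T^{k+1}$, then $w_z=0$ there and $w_y$ is even. In that case $w_y$ would have an interior local minimum, which the first equation excludes.

Finally, if the minimum is attained on $\{t=0\}$, then $w_s=(w_y+w_z)/\sqrt2$ has a negative local minimum there. This contradicts $\Delta w_s=(\Lambda+n/s^2)w_s-h_s$, since $h_s\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm (a)}]
Let $X$ be the field with $(y,z)$ components $(2z/y^3,\,1/y^2)$, and let $e(w)=\frac12|\nabla w|^2+G(w)$. Every solution $w=w(s,t)$ satisfies, in $\{st>0\}$,
\begin{equation}\label{poh}
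\dv\big\{e(w)X-(X\cdot\nabla w)\nabla w\big\}=\theta\,e(w)+\frac{6z}{y^4}\,w_y^2,
\end{equation}
where
$$
\theta:=\dv X=\frac z{y^2}\Big(\frac{2n}{y^2-z^2}-\frac6{y^2}\Big).
$$
Since $n\geq3$, we have $\theta>0$ in $\cO$.

We subtract the identities \eqref{poh} for $v$ and $\tilde v$, integrate over $B_R\cap\{s>\delta,\,t>\delta\}$, and let $\delta\to0$. The fluxes through $\{s=\delta\}$ and $\{t=\delta\}$ are $O(\delta^n)$. On $\partial B_R$ we have $v=\tilde v$ and $\nabla T=T_\nu\,\nu$, where $\nu$ is the outer normal. The resulting integrands are even, and we obtain
\begin{multline*}
\int_{\cO\cap B_R}\Big\{\theta\big[\,2\nabla S\cdot\nabla T+G(S+T)-G(S-T)\big]+\frac{24z}{y^4}S_yT_y\Big\}\\
=-2\int_{\cO\cap\partial B_R}(X\cdot\nabla S)\,T_\nu .
\end{multline*}
The right-hand side is nonnegative, since $T_\nu\leq0$ and $X\cdot\nabla S\geq0$. By \eqref{ST}, each term on the left is nonpositive. Moreover, $G(S+T)<G(S-T)$ wherever $S$ and $T$ are both positive. Hence $ST\equiv0$ in $\cO\cap B_R$. As $S=u>0$ on $\cO\cap\partial B_R$, the function $T$ vanishes at some interior point. By the strong maximum principle, $v\equiv\tilde v\equiv u$.

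Now let $\Omega$ and $w$ be as in the statement, and take $B_R\supset\Omega$. By induction, $\tilde v^k\leq w\leq v^k$ in $\Omega$ for all $k$. Hence $w\equiv u$.

In particular, a minimizer of $\cE(\cdot,B_R)$ among functions with values in $[-1,1]$ and equal to $u$ on $\partial B_R$ must be $u$. Indeed, it solves the equation because $f(\pm1)=0$. Since $R$ is arbitrary, $u$ is a global minimizer.
\end{proof}

\section{Minimality without concavity}

In this section we assume only \eqref{bist}, and $u$ is the saddle-shaped solution. By a \emph{competitor} we mean a Lipschitz function with values in $[-1,1]$ which equals $u$ outside a compact set. Energies of competitors are compared in a bounded set outside of which they all equal $u$.

\begin{lemma}\label{rearr}
For every competitor $v$ there is a competitor $v^*=v^*(s,t)$ with $|v^*|<1$ and $v^*_s\geq0\geq v^*_t$, whose energy is not larger than that of $v$.
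\end{lemma}

\begin{proof}
Let $v=u$ outside $\{s,t\leq R\}$, and let $\rho<1$ be the maximum of $|u|$ on this set. Truncating $v$ at $\pm\rho$ on this set does not increase the energy, so we may assume that $|v|\leq\rho$ there. Choose $R'>R$ such that $u>\rho$ in $\{s\geq R',\,t\leq R\}$. For each $x^2$, the function $v(\cdot,x^2)$ on $\{|x^1|\leq R'\}$ is constant on the boundary, and this constant is its maximum. Replace this function by its radially nondecreasing rearrangement.

We use the standard properties of rearrangement \cite{K,LL}. It preserves the integral of $G(v)$. By the P\'olya-Szeg\H{o} inequality, it increases neither the $L^2$ norm nor the $L^\infty$ norm of $\nabla_{x^1}v$. It is a contraction in $L^2$ and in $L^\infty$ so, by taking difference quotients, the same is true for $\nabla_{x^2}v$. The slices with $|x^2|\geq R$ are unchanged, since $u_s\geq0$. We thus obtain a competitor which is radial and nondecreasing in $x^1$.

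We now do the same in the variable $x^2$, with the nonincreasing rearrangement. Since rearrangement preserves order, the symmetry and monotonicity in $x^1$ are retained.
\end{proof}

Consider the even $C^1$ function
$$
\kappa(g)=\begin{cases}\frac54g^2&\text{if }|g|\leq\frac1{10},\\[1mm] \frac14|g|-\frac1{80}&\text{if }|g|\geq\frac1{10}.\end{cases}
$$
Given positive numbers $s,t,p,q$ and $g\in\R$, we set
\begin{equation}\label{beta}
\begin{gathered}
M=p^2+q^2,\qquad Y=sp+tq,\qquad k=(s+t)\kappa'(g),\\
J=1+\frac{k(p-q)}Y,\qquad
\Gamma=\kappa(g)\Big\{2pq+nM\frac{(s+t)^2}{2st}\Big\}-g(p^2-q^2),\\
\beta_1=Jp-\frac{s\Gamma+kM/2}Y,\qquad\beta_2=Jq-\frac{t\Gamma-kM/2}Y .
\end{gathered}
\end{equation}

\begin{lemma}\label{alg}
Let $n\geq4$, $\zeta=(s-t)/(s+t)$, and $\ep=(p-q)/(p+q)$. If $\zeta\ep\geq0$ and $|\ep|\leq|\zeta|$, then $J>0$ and
\begin{equation}\label{key}
e^{-2g}(\beta_1)_+^2+e^{2g}(\beta_2)_+^2\leq JM .
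\end{equation}
\end{lemma}

We first show how this inequality yields minimality.

\begin{proof}[Proof of Theorem~\ref{main}{\rm (b)}]
Let $v$ be a competitor with the properties in Lemma~\ref{rearr}. We work in the open quadrant of the $(s,t)$ plane with the measure $(st)^n\,ds\,dt$, and $\dv$ is the divergence for this measure. The field $X=(s,-t)$ has zero divergence and is tangent to the hyperbolas $\{st=c\}$. Let $p=u_s$ and $q=-u_t$, so that $Y=X\cdot\nabla u>0$. We have $\zeta=z/y$ and $\ep=u_y/u_z$. By \eqref{mono} and \eqref{slope}, the hypotheses of Lemma~\ref{alg} hold at every point.

Replacing $v$ by $(1-\delta)v+\delta u$ and letting $\delta\to0$ at the end, we may assume that $X\cdot\nabla v\geq\delta Y$. Along each hyperbola, both $u$ and $v$ then increase strictly from $-1$ to $1$. Hence the relation
$$
v\big(se^{-g},te^{g}\big)=u(s,t)
$$
defines a function $g=g(s,t)$, and $\Phi(s,t)=(se^{-g},te^g)$ is a locally bi-Lipschitz map of the quadrant onto itself. If $v=u$ outside $(0,R]^2$, then $g=0$ outside this square and $|g|\leq\log(R^2/(st))$ inside it. All the integrals below are taken over $(0,R]^2\cap\{st>c\}$, a set which is invariant under $\Phi$.

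The Jacobian of $\Phi$ is $j=1-X\cdot\nabla g>0$. Define
$$
N=(P,-Q):=j\nabla u+Y\nabla g .
$$
Then $X\cdot N=sP+tQ=Y$. By the chain rule, $j\,(\nabla v)\circ\Phi=(e^gP,-e^{-g}Q)$. In particular $P\geq0$ and $Q\geq0$, and
\begin{equation}\label{dir}
\int|\nabla v|^2=\int\frac{e^{2g}P^2+e^{-2g}Q^2}j .
\end{equation}

We turn to the potential energy. Let
$$
Z=gX+(s+t)\,\kappa(g)\,(1,1).
$$
Since $\kappa\geq0$ and $f(u)(u_s+u_t)\geq0$, we have
\begin{align}
\int\{G(v)-G(u)\}&=-\int G(u)\,X\cdot\nabla g=-\int f(u)\,gX\cdot\nabla u\notag\\
&\geq-\int f(u)\,Z\cdot\nabla u=\int\Delta u\;Z\cdot\nabla u\notag\\
&=\int\Big\{\frac M2\dv Z-DZ(\nabla u,\nabla u)\Big\}+O(c^n|\log c|).\label{pot}
\end{align}
The error is the boundary term on $\{st=c\}$.

In the last integrand, the terms which do not contain $\nabla g$ add up to $\Gamma$. Let $V=X+k(1,1)$, so that $V\cdot\nabla u=JY$ and $V\cdot N=Y+k(P-Q)$. Since $\nabla g=(N-j\nabla u)/Y$, the terms which contain $\nabla g$ add up to
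$$
\Big(\frac M2V-JY\nabla u\Big)\cdot\nabla g=\frac{jJM}2-J(pP+qQ)+\frac M2+\frac{kM}{2Y}(P-Q).
$$
We combine \eqref{dir} and \eqref{pot}, and write $\Gamma=\Gamma\,(sP+tQ)/Y$. Up to the error $O(c^n|\log c|)$, the energy of $v$ minus that of $u$ is at least
$$
\int\Big\{\frac{e^{2g}P^2+e^{-2g}Q^2}{2j}+\frac{jJM}2-\beta_1P-\beta_2Q\Big\}.
$$
The sum of the first two terms is at least $(JM)^{1/2}(e^{2g}P^2+e^{-2g}Q^2)^{1/2}$. By \eqref{key} and the Cauchy-Schwarz inequality, the integrand is nonnegative. We conclude by letting $c\to0$.
\end{proof}

It remains to prove the pointwise inequality.

\begin{proof}[Proof of Lemma~\ref{alg}]
The statement is invariant under $(s,t,p,q,g)\mapsto(t,s,q,p,-g)$, so we may assume that $g\geq0$. By homogeneity we may take
$$
s=1+\zeta,\quad t=1-\zeta,\quad p=a(1+\ep),\quad q=a(1-\ep),\quad a=\frac1{1+\zeta\ep}.
$$
Then $Y=2$, $M=2a^2(1+\ep^2)$, and $J=1+2a\ep\kappa'\geq1/2$. Moreover,
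\begin{align*}
\beta_1&=a^2\big\{1+s\ep+\zeta\ep^2-\kappa'(1-2\ep-\ep^2)+2s\ep g\big\}-s\lambda,\\
\beta_2&=a^2\big\{1-t\ep-\zeta\ep^2+\kappa'(1+2\ep-\ep^2)+2t\ep g\big\}-t\lambda,
\end{align*}
where $\lambda=a^2\kappa\,\{1-\ep^2+2n(1+\ep^2)/(st)\}$. Decreasing $\lambda$ can only increase the left-hand side of \eqref{key}. In particular, we may assume that $n=4$. Note also that $\ep^2\leq\zeta\ep\leq1$.

\medskip
\emph{Case 1: $0\leq g\leq1/10$.} Let
$$
\ell=\frac{45}{4-3\zeta^2}\in\Big[\frac{45}4,45\Big],\qquad L=g\ell .
$$
Then $gL\leq9/20$. Since $\ell\leq\frac54+10/(1-\zeta^2)$, we may replace $\lambda$ by the smaller number $a^2g^2\ell$. After doing so,
$$
(1+2g)p-\beta_1=a^2g\,(U+V),\qquad\beta_2-(1-2g)q=a^2g\,(U-V),
$$
where
$$
U=U_0+\zeta L,\quad V=V_0+L,\qquad U_0=\tfrac92-\tfrac52\ep^2,\quad V_0=2\zeta\ep^2-5\ep .
$$
Completing squares gives
$$
\frac{\beta_1^2}{1+2g}+\frac{\beta_2^2}{1-2g}-JM=\frac{2a^4g^2}{1-4g^2}\,\Theta-4a^2g^2\ell,
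$$
with $\Theta:=U^2+V^2-4gUV$. Since $e^{\pm2g}\geq1\pm2g$, it is enough to prove that
\begin{equation}\label{theta}
\Theta\leq2\ell(1-4g^2)(1+\zeta\ep)^2 .
\end{equation}

We have
$$
\Theta=U_0^2+V_0^2-4gL(U_0+\zeta V_0)+L^2(1+\zeta^2)+\Theta',
$$
where $\Theta'=-4gU_0V_0+L(9\zeta-\zeta\ep^2-10\ep)-4g\zeta L^2$. From $\ep^2\leq\zeta\ep\leq1$ we get
$$
U_0^2+V_0^2\leq\tfrac{81}4+\tfrac52\zeta\ep,\qquad U_0+\zeta V_0\geq\tfrac92-\tfrac{15}2\zeta\ep .
$$
We claim that $\Theta'\leq9|\zeta|L-4g|\zeta|L^2$. If $\zeta\geq0$, this follows from $-4gU_0V_0\leq90g\ep\leq10L\ep$. If $\zeta<0$, then $U_0V_0\geq0$. Hence $\Theta'\leq2|\zeta|L+4g|\zeta|L^2$, and the claim follows from $8gL\leq7$. Therefore, with $\omega=|\zeta|$,
$$
\Theta\leq\tfrac{81}4+9\omega L-18gL+L^2(1+\omega^2-4g\omega)+16\zeta\ep .
$$
Since $4\ell(1-4g^2)\geq16$, inequality \eqref{theta} reduces to
\begin{equation}\label{two}
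\frac{81}{4\ell}+9\omega g-10g^2+g^2\ell(1+\omega^2-4g\omega)\leq2 .
\end{equation}

The left-hand side of \eqref{two} is nondecreasing in $g$, because $2\ell(1+\omega^2-6g\omega)\geq22.5\cdot0.91>20$. At $g=1/10$, inequality \eqref{two} is equivalent to
$$
25-114\omega+135\omega^2+45\omega^3(2-3\omega)\geq0 .
$$
This holds for $\omega\leq2/3$, since $114^2<4\cdot25\cdot135$. On $[2/3,1]$ the polynomial is concave, and its values at the endpoints are $9$ and $1$.

\medskip
\emph{Case 2: $g\geq1/10$.} We return to the true value of $\lambda$ for $n=4$. Now $J$ does not depend on $g$, and $\beta_1$ and $\beta_2$ are affine in $g$. More precisely, $\beta_2=B-c\,(g-\frac1{10})$ and $\partial_g\beta_1=-cs/t$, where
$$
B=a^2\Big\{\frac54+\Big(\frac12-\frac{4t}5\Big)\ep-\Big(\zeta+\frac14\Big)\ep^2-\frac A{80}\Big\},\qquad c=a^2\Big\{\frac A4-2t\ep\Big\},
$$
and
$$
A=t(1-\ep^2)+\frac{8(1+\ep^2)}s\geq4+3t+(4+t)\ep^2 .
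$$
Here we used $8/s\geq4+2t$. Since $t\leq1$ when $\ep>0$, we have $c>0$.

Let $b_1=e^{-g}(\beta_1)_+$, $b_2=e^g(\beta_2)_+$, and $D(g)=b_1^2+b_2^2-JM$. This is a $C^1$ function of $g$, and $D(1/10)\leq0$ by Case~1. It suffices to show that $D'\leq0$ wherever $D\geq0$. The function $b_1$ is nonincreasing, and so is $b_2$ where $\beta_2\leq c$. Thus we only need to consider those $g$ at which $\beta_2>c$.

If $\zeta<0$ there is no such $g$. Indeed, then $\ep\leq0$ and $t\geq1$, so
$$
B\leq a^2\Big\{\frac54+\Big(\frac{4t}5+\frac12\Big)|\ep|\Big\}\leq a^2\Big\{\frac74+2t|\ep|\Big\}\leq c .
$$

Let $\zeta\geq0$. Then $\ep\geq0$, $t\leq1\leq s$, and $JM\geq2a^2$. We have $B\leq\frac65a^2(1+\zeta\ep)=\frac65a$. In addition,
$$
\tfrac54c-B\geq a^2\big\{0.05+0.975\,t-(0.5+1.7\,t)\,\ep+1.875\,\ep^2\big\}\geq0,
$$
because $(0.5+1.7t)^2\leq0.25+4.59t\leq7.5\,(0.05+0.975t)$. Hence
$$
\frac{\beta_2}c\leq1.35-g .
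$$
If $\beta_2>c$ for some $g$, then $r=B/c\in(1,\frac54]$. Maximizing in $g$, we get
$$
b_2\leq e^{1/10}B\,\frac{e^{r-1}}r\leq\frac65\cdot\frac45\,e^{0.35}a<1.363\,a .
$$
Where $D\geq0$ we therefore have $b_1^2\geq2a^2-b_2^2\geq0.14\,a^2$, and so $b_1\geq0.27\,b_2$. At such a point, if $\beta_2>c$,
\begin{align*}
\frac{D'}2&=b_2^2\Big(1-\frac c{\beta_2}\Big)-b_1^2-e^{-g}\,\frac st\,c\,b_1\\
&\leq b_2^2\Big\{\frac c{\beta_2}\Big(\frac{\beta_2}c-1-0.27e^{-2g}\Big)-0.07\Big\}.
\end{align*}
The expression in the inner parentheses is at most $0.35-g-0.27(1-2g)\leq0.034$. Since $c/\beta_2<1$, we obtain $D'<0$, and the proof is complete.
\end{proof}

\end{document}
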